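\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\sP}{\mathsf P}
\newcommand{\sI}{\mathsf I}
\newcommand{\step}[2]{\bigskip\noindent\emph{\textbf{Step~#1. #2}}\par\nopagebreak\medskip}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{On the possible shapes of the Parisi measure for mixed \(p\)-spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Aronow and Lopatto~\cite{AL} proved that mixed \(p\)-spin glasses with Ising spins can break replica symmetry in any finite number of steps. It was left open which patterns involving full replica symmetry breaking can occur, and no Ising model was known whose Parisi measure is supported on two or more disjoint intervals. We prove that every finite succession of isolated atoms and intervals occurs, on an open set of parameters. The construction adds interactions of high degree one at a time, each of them invisible to the stability conditions at the overlaps already present. The same mechanism shows that the Parisi measure need not be stochastically increasing in the inverse temperature: in the Ising \(2+p\) model, cooling can turn full replica symmetry breaking into one-step replica symmetry breaking.
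\end{abstract}

\section{Introduction}

\subsection{The model}

By a \emph{model} we mean a power series
\[
\xi(r)=\sum_{p\ge2}c_p\,r^p,\qquad c_p\ge0,\quad c_2>0,
\]
that converges at some \(r>1\). The associated Hamiltonian is the centered Gaussian field \(H_N\) on \(\{-1,1\}^N\) such that
\[
\E\bigl[H_N(\sigma^1)H_N(\sigma^2)\bigr]=N\,\xi\Bigl(\frac{\sigma^1\cdot\sigma^2}{N}\Bigr).
\]
The choice \(\xi(r)=r^2/2\) gives the Sherrington-Kirkpatrick (SK) model. At inverse temperature \(\beta>0\) and external field \(h\in\R\), the free energy is
\[
F_N(\beta,h)=\frac1N\,\E\log\sum_{\sigma\in\{-1,1\}^N}\exp\Bigl(\beta H_N(\sigma)+h\sum_{i=1}^N\sigma_i\Bigr).
\]

\subsection{The Parisi formula}

We use a normalization in which different temperatures are easy to compare. For a probability measure \(\mu\) on \([0,1]\), put
\[
\gamma(s)=\beta\mu([0,s]),\qquad L_\beta(x)=\frac1\beta\log\bigl(2\cosh\beta x\bigr),
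\]
and let \(v\) be the weak solution on \([0,1]\times\R\) of
\begin{equation}\label{eq:pde}
\partial_sv+\frac{\xi''(s)}2\Bigl(v_{xx}-\gamma(s)\bigl(1-v_x^2\bigr)\Bigr)=0,\qquad v(1,\cdot)=L_\beta .
\end{equation}
Then \(\beta v(s,x/\beta)\) differs from the solution of the usual Parisi equation by a function of \(s\) alone. The Parisi functional is
\begin{equation}\label{eq:functional}
\cP(\mu)=v(0,h/\beta)+\frac12\int_0^1\xi''(s)(1-s)\gamma(s)\,ds,
\end{equation}
and the Parisi formula \cite{Gue,Tal,Pan} reads
\[
\lim_{N\to\infty}F_N(\beta,h)=\beta\min_\mu\cP(\mu).
\]
The minimizer is unique \cite{ACu} and is called the \emph{Parisi measure} of \((\xi,\beta,h)\). One speaks of \(k\)-step replica symmetry breaking (\(k\)-RSB) when its support has \(k+1\) points, and of full replica symmetry breaking when its support contains an interval.

\subsection{The shape of the Parisi measure}

Let \(w=w_1\cdots w_n\) be a word in the two letters \(\sP\) and \(\sI\). A measure on \([0,1]\) has \emph{type} \(w\) if its support has exactly \(n\) connected components and the \(i\)-th one from the left is a point when \(w_i=\sP\), and an interval of positive length when \(w_i=\sI\). The types \(\sP\) and \(\sI\) both occur in the SK model. Our main result is that all other types occur as well.

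\begin{theorem}\label{thm:types}
Let \(h\in\R\), \(n\ge2\) and \(w\in\{\sP,\sI\}^n\). There exist an even polynomial model \(\xi\) with \(n\) terms and \(\beta>0\) such that the Parisi measure of \((\xi,\beta,h)\) has type \(w\). The type is unchanged under sufficiently small perturbations of \(\beta\), of \(h\), and of the model in \(C^4([0,1])\).
\end{theorem}

In these examples, the measure has a positive density inside each interval of its support.

Our second result concerns the dependence on the temperature. Write \(\mu_\beta\) for the Parisi measure at \(h=0\). Auffinger and Chen~\cite{ACl} proved that \(\int\xi\,d\mu_\beta\) is nondecreasing in \(\beta\), and presented this as a partial result towards an expected stochastic monotonicity of \(\mu_\beta\). For the usual stochastic order, this monotonicity fails.

\begin{theorem}\label{thm:melt}
Let \(1<\beta<\beta'\). For every sufficiently large integer \(p\) there exists \(b>0\) such that, for the model \(\xi(r)=r^2/2+br^p\) at \(h=0\),
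\begin{enumerate}
\item \(\mu_\beta\) has type \(\sI\sP\), and \(\mu_\beta(\{0\})=0\);
\item \(\mu_{\beta'}\) has type \(\sP\sP\), and \(\mu_{\beta'}(\{0\})>0\).
\end{enumerate}
In particular, \(\mu_{\beta'}([0,s])>\mu_\beta([0,s])\) for all small \(s\ge0\).
\end{theorem}

\begin{remark}
The failure of stochastic domination is also stable under small perturbations of \(\xi\). Taking \(p\) even, we may therefore perturb the examples of both theorems so that \(c_k>0\) exactly when \(k\) is even. For such models at \(h=0\), the Parisi measure is the limit law of \(|\sigma^1\cdot\sigma^2|/N\), where \(\sigma^1,\sigma^2\) are independent samples from the Gibbs measure \cite{TalPM}. The two phenomena thus occur for the overlap distribution itself.
\end{remark}

\begin{remark}
The reason for Theorem~\ref{thm:melt} is as follows. Once the \(p\)-spin term has frozen, the SK term feels an effective inverse temperature that is almost constant. Its first correction, computed in \eqref{eq:heating}, \emph{decreases} as \(\beta\) grows. Cooling the system thus slightly heats its lower level.
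\end{remark}

\subsection{The known phases}

For the SK model at zero field, Zhou~\cite{Zsk} proved that the Parisi measure has type \(\sI\) just below the critical temperature. Lopatto~\cite{Lop} extended this to all \(\beta>1\), and treated an external field in~\cite{Lop2}. For the pure \(p\)-spin models with \(p\ge3\), Zhou~\cite{Z1,Z2} established the succession of types \(\sP\), \(\sP\sP\), \(\sP\sI\) predicted by Gardner~\cite{Gar}. Aronow and Lopatto~\cite{AL} realized the type \(\sP\cdots\sP\), of any length, at zero field. To our knowledge, no other type had been shown to occur with Ising spins. Spherical models, whose functional is explicit, were known to have further phases; see Crisanti and Leuzzi~\cite{CL} for the analogue of \(\sI\sP\), and \cite{AZ,Zsp} for rigorous results at zero temperature. We do not address supports with infinitely many components.

Our starting point is the observation of Mourrat and Schertzer~\cite{MS} that a \(p\)-spin term added to the SK model can change the phase without being detected by the de Almeida-Thouless criterion at the origin. They use it to show that a local criterion misses a transition. We use it constructively: we describe each component of the support by a local criterion, which then survives the addition of the new term.

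The closest work is \cite{AL}, where a term \(br^p\) with \(p\) large is added to a \(k\)-RSB model in order to create one more atom. The limit problem \eqref{eq:limit} below, the role of the entropy, and the division of \([0,1]\) into three regions in the proof of Proposition~\ref{prop:freeze} all appear there. Earlier multiscale constructions are due to Derrida~\cite{Der} and Talagrand~\cite{TalM}. The method of \cite{AL} is finite-dimensional and is applied near the threshold where the new atom appears. Here we need lower levels that contain intervals, and estimates that are uniform down to zero temperature, because the new atom only opens into an interval when \(\beta\) is exponentially large in \(p\). Excluding gaps in the support through higher derivatives of the first variation is an idea that we take from \cite{Zsk,Z2}; the derivative formulas go back to \cite{ACp}.

\section{Proof of Theorem~\ref{thm:types}}

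Throughout, \(Z\) is a standard Gaussian random variable and \(\varphi_t\) is the centered Gaussian density of variance \(t\).

\step{1}{Local criteria for a point and for an interval.}

The function \(v\) is even in \(x\), its \(x\)-derivatives of order at least one are bounded and continuous, \(|v_x|<1\), and \(v_{xx}>0\); see \cite{ACp,JTd}. Let \(X\) solve
\[
dX_s=\xi''(s)\gamma(s)v_x(s,X_s)\,ds+\sqrt{\xi''(s)}\,dW_s,\qquad X_0=h/\beta,
\]
where \(W\) is a Brownian motion. Inside expectations, the derivatives of \(v\) are evaluated at \((s,X_s)\). Define
\[
\Gamma(s)=\E v_x^2,\qquad A(s)=\E v_{xx}^2,\qquad B(s)=\E v_{xxx}^2,\qquad D(s)=\E v_{xx}^3 .
\]
Differentiating \eqref{eq:pde} in \(x\) shows that, along \(X\), the drifts of \(v_x\), \(v_{xx}\) and \(v_{xxx}\) are \(0\), \(-\xi''\gamma v_{xx}^2\) and \(-3\xi''\gamma v_{xx}v_{xxx}\). By It\^o's formula, the four functions above are Lipschitz and, almost everywhere,
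\begin{equation}\label{eq:ito}
\begin{aligned}
\Gamma'&=\xi''A,& A'&=\xi''(B-2\gamma D),\\
B'&=\xi''\,\E\bigl[v_{xxxx}^2-6\gamma v_{xx}v_{xxx}^2\bigr],\qquad& D'&=3\xi''\,\E\bigl[v_{xx}v_{xxx}^2-\gamma v_{xx}^4\bigr].
\end{aligned}
\end{equation}
In particular, \(\Gamma\) is \(C^1\) and increasing. Along \(X\), the process \(v_{xx}-\beta(1-v_x^2)\) has drift \(\xi''(\beta-\gamma)v_{xx}^2\ge0\) and vanishes at time \(1\). Starting \(X\) from an arbitrary point \((s,x)\) therefore gives
\begin{equation}\label{eq:curv}
v_{xx}\le\beta(1-v_x^2).
\end{equation}

Set
\[
G(q)=\frac12\int_0^q\xi''(s)\bigl(s-\Gamma(s)\bigr)\,ds,\qquad K=\{q\in[0,1]:G(q)=\min G\}.
\]
We use the following results of Jagannath and Tobasco \cite[Proposition~1.1 and Section~3]{JT}, obtained independently by Chen~\cite{Ch}. The derivative of \(\cP\) at \(\mu\) in the direction \(\nu-\mu\) is \(\beta\int G\,d(\nu-\mu)\), and \(\mu\) is the Parisi measure if and only if \(\supp\mu\subset K\). We also use that, when \(h=0\), the support of the Parisi measure contains \(0\) \cite[Theorem~1]{ACp}.

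Put \(R=A-1/\xi''\), so that \(\Gamma'-1=\xi''R\). Since \(G'(1)>0\) and \(G'(0)\le0\), the first and second order conditions for a minimum give
\begin{equation}\label{eq:contact}
q<1,\qquad\Gamma(q)=q,\qquad R(q)\le0\qquad\text{for every }q\in K.
\end{equation}
With \(\kappa=\xi'''/(\xi'')^3\) and \(M=(B+\kappa)/(2D)\), the identities \eqref{eq:ito} yield, almost everywhere,
\begin{equation}\label{eq:RM}
R'=2\xi''D\,(M-\gamma),\qquad 2D^2M'(s)=\Theta(s,\gamma(s)),
\end{equation}
where \(\Theta\) is the continuous function
\[
\Theta(s,g)=D\Bigl(\xi''\,\E\bigl[v_{xxxx}^2-6gv_{xx}v_{xxx}^2\bigr]+\kappa'\Bigr)-3\xi''(B+\kappa)\,\E\bigl[v_{xx}v_{xxx}^2-gv_{xx}^4\bigr].
\]

Now let \(\mu\) be the Parisi measure. We call a compact interval \(J\subset[0,1)\)
\begin{itemize}
\item a \emph{\(\sP\)-window} if \(R<0\) on \(J\);
\item an \emph{\(\sI\)-window} if \(\Theta(s,g)>0\) for all \(s\in J\) and \(0\le g\le\gamma(\max J)\).
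\end{itemize}

\begin{lemma}\label{lem:window}
A \(\sP\)-window contains at most one point of \(K\). If an \(\sI\)-window contains two points \(s_1<s_2\) of \(K\), then \([s_1,s_2]\subset\supp\mu\) and \(\gamma=M\) on \([s_1,s_2)\).
\end{lemma}

\begin{proof}
On a \(\sP\)-window, \(\Gamma(s)-s\) is strictly decreasing, so the first claim follows from \eqref{eq:contact}.

On an \(\sI\)-window, \(M\) is strictly increasing. Suppose that \((s_1,s_2)\setminus\supp\mu\) has a connected component \((r_1,r_2)\). Its endpoints belong to \(K\), and \(\gamma\) is constant on it. By \eqref{eq:RM}, \(R'\) vanishes at most once there, and can only change sign from negative to positive. Hence \(R<\max(R(r_1),R(r_2))\le0\) on \((r_1,r_2)\). This contradicts \(\Gamma(r_1)-r_1=\Gamma(r_2)-r_2\). So \([s_1,s_2]\subset\supp\mu\subset K\). It follows that \(R=0\) on this interval, and \eqref{eq:RM} and right continuity give \(\gamma=M\) on \([s_1,s_2)\).
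\end{proof}

A \emph{cover} is a finite family of disjoint windows \(J_1<\dots<J_n\) whose interiors, relative to \([0,1]\), together contain \(K\). We say that \((\xi,\beta,h)\) is \emph{stable of type \(w\)} if it has a cover in which \(J_i\) is a \(w_i\)-window, each \(\sP\)-window contains a point of \(\supp\mu\), and each \(\sI\)-window contains at least two. By Lemma~\ref{lem:window}, \(\mu\) then has type \(w\), with the positive density \(M'/\beta\) inside each interval.

\step{2}{Persistence of the criteria.}

Fix \(q\in(0,1]\). Given \((\xi_k,\beta_k,h_k,\mu_k)\) and \((\xi,\beta,h,\mu)\), we say that \emph{the data converge on \([0,q]\)} if the following hold: \(\xi_k\to\xi\) in \(C^4([0,q])\); the \(\gamma_k\) are uniformly bounded and converge to \(\gamma\) almost everywhere on \([0,q]\); \(h_k/\beta_k\to h/\beta\); and \((v_k-v)(q,\cdot)\) tends to zero uniformly on \(\R\), together with each of its derivatives. When \(q<1\), this does not require \(\beta_k\to\beta\).

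\begin{lemma}\label{lem:cont}
Suppose that the data converge on \([0,q]\).
\begin{enumerate}
\item \(v_k-v\) and each of its \(x\)-derivatives tend to zero uniformly on \([0,q]\times\R\). Moreover, \(G_k\), \(R_k\), \(\Theta_k\) converge to \(G\), \(R\), \(\Theta\), uniformly for \(s\in[0,q]\) and bounded \(g\).
\item Suppose also that \(\mu_k\) and \(\mu\) are the Parisi measures, and that \(J_1,\dots,J_n\subset[0,q)\) is a cover for \(\mu\). Then, for large \(k\), each \(J_i\) is a window of the same kind for \(\mu_k\), and their interiors contain \(K_k\cap[0,q]\). If \(J_i\) contains at least one, or at least two, points of \(\supp\mu\), then the same is true of \(\supp\mu_k\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(\mathsf H_t\) denote convolution with \(\varphi_t\). The function \(u=v_x\) satisfies
\[
u(s)=\mathsf H_{\xi'(q)-\xi'(s)}u(q)+\frac12\int_s^q\xi''(r)\gamma(r)\,\partial_x\mathsf H_{\xi'(r)-\xi'(s)}\bigl(u(r)^2\bigr)\,dr .
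\]
Recall that \(\|\partial_x\mathsf H_t\psi\|_\infty\le t^{-1/2}\|\psi\|_\infty\), \(\xi''\ge\xi''(0)>0\) and \(|u|\le1\). After \(j\) differentiations, the right side is affine in \(\partial_x^ju\). Induction on \(j\) and Gronwall's lemma with the kernel \((r-s)^{-1/2}\) thus bound \(\partial_x^ju_k\) uniformly in \(k\). Subtracting the equations for \(u_k\) and \(u\) now gives, for the supremum norm of the derivatives of order at most \(j\),
\[
\|u_k(s)-u(s)\|_{C^j}\le o(1)+C_j\int_s^q(r-s)^{-1/2}\|u_k(r)-u(r)\|_{C^j}\,dr .
\]
So \(u_k\to u\) with all derivatives, and integrating \eqref{eq:pde} in time gives \(v_k-v\to0\). If the diffusions are driven by the same Brownian motion, Gronwall's lemma shows that they converge uniformly in probability on \([0,q]\). This proves the first claim.

Outside the interiors of the \(J_i\), the function \(G-\min G\) is bounded below by a positive constant. Since \(G_k\to G\) uniformly on \([0,q]\), these interiors contain \(K_k\cap[0,q]\) for large \(k\). As \(\max J_i\notin\supp\mu\), we have \(\gamma_k(\max J_i)\to\gamma(\max J_i)\), so the strict inequalities defining a window persist. Finally, since \(\gamma_k\to\gamma\) almost everywhere, each neighborhood of a point of \(\supp\mu\) meets \(\supp\mu_k\) for large \(k\).
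\end{proof}

With \(q=1\), the first claim shows that \(\cP\) is jointly continuous in \((\xi,\beta,h,\mu)\). By compactness and uniqueness, the Parisi measure depends continuously on \((\xi,\beta,h)\). By the second claim, \emph{being stable of type \(w\) is an open condition}.

The induction starts from the SK model at \(h=0\). For \(\beta\le1\) and \(\mu=\delta_0\), we have \(v=L_\beta\), \(\Gamma(0)=0\), and \(\Gamma'(s)=\beta^2\E\sech^4(\beta X_s)<1\) for \(s>0\). So \(K=\{0\}\), and \(\delta_0\) is the Parisi measure. If \(\beta<1\), then \(R(0)<0\), and the model is stable of type \(\sP\).

If \(\beta=1\), then \((v_{xx},v_{xxx},v_{xxxx})=(1,0,-2)\) at the origin, so \(\Theta(0,g)=4\) for every \(g\). Hence, for some small \(\eta>0\) and all \(\beta\) close to \(1\),
\begin{equation}\label{eq:SK}
\text{the interval \([0,\eta]\) is an \(\sI\)-window and forms a cover for \((r^2/2,\beta,0)\).}
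\end{equation}
For \(\beta>1\), the support contains \(0\). It is not reduced to \(\{0\}\), since \(\delta_0\) would give \(R(0)=\beta^2-1>0\). For \(\beta\) slightly larger than \(1\), the SK model is therefore stable of type \(\sI\).

\step{3}{Adding an interaction of high degree.}

Fix a model \(\xi\), and let \(f(g)\) be the minimum of the Parisi functional for \((\xi,g,0)\). We say that \(b>0\) is \emph{matched with} \(\beta_0>0\) if \(\beta_0\) is the unique minimizer on \((0,\infty)\) of
\begin{equation}\label{eq:limit}
g\longmapsto f(g)+\frac{bg}2 .
\end{equation}

\begin{lemma}\label{lem:match}
The function \eqref{eq:limit} is strictly convex in the variable \(\tau=1/g\), and every \(\beta_0>0\) is matched with some \(b>0\).
\end{lemma}

\begin{proof}
The limit free energy \(F(g)=gf(g)\) is convex in \(g\), so \(f(1/\tau)=\tau F(1/\tau)\) is convex in \(\tau\). The term \(b/(2\tau)\) is strictly convex.

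If \(g<g'\), any \(\gamma\) admissible at inverse temperature \(g\) becomes admissible at \(g'\) after adding an atom at \(1\). Since \(L_{g'}<L_g\), this strictly lowers the functional. Thus \(f(1/\tau)\) is convex and strictly increasing, and it has a subgradient \(\mathfrak s>0\) at \(\tau=1/\beta_0\). Take \(b=2\mathfrak s/\beta_0^2\).
\end{proof}

We record two elementary facts, valid for any model and any \(\mu\). First,
\begin{equation}\label{eq:sandwich}
|x|\le v(s,x),\qquad\text{and}\qquad v(s,x)\le L_g(x)\quad\text{if }0<g\le\gamma(s).
\end{equation}
This follows from the comparison principle: \(\pm x\) solve \eqref{eq:pde}, while \(L_g\ge L_\beta\) is a supersolution on \([s,1]\) because \(L_g''=g(1-(L_g')^2)\).

Second, suppose that \(\gamma=g>0\) on \([s,s')\), and let \(t=\xi'(s')-\xi'(s)\). The Cole-Hopf transformation gives
\begin{equation}\label{eq:CH}
e^{gv(s,y)}=e^{-g^2t/2}\,\E\,e^{gv(s',y+\sqrt tZ)},
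\end{equation}
and the transition density of \(X\) from \((s,y)\) to \((s',x)\) is
\begin{equation}\label{eq:transition}
\varphi_t(x-y)\exp\bigl(gv(s',x)-gv(s,y)-g^2t/2\bigr).
\end{equation}
The function \(2\cosh(gy)\) is invariant under the operation in \eqref{eq:CH}. So, with \(\omega(x)=2\cosh(gx)-e^{gv(s',x)}\),
\begin{equation}\label{eq:omega}
e^{gv(s,y)}=2\cosh(gy)-e^{-g^2t/2}\,\E\,\omega(y+\sqrt tZ),\qquad 0\le\omega(x)\le e^{-g|x|},
\end{equation}
where the bounds on \(\omega\) come from \eqref{eq:sandwich}.

In the next statement, the subscript \(0\) on \(\gamma\), \(v\), \(G\), \(K\) refers to the Parisi measure of \((\xi,\beta_0,0)\). We write \(q_p=1-p^{-3}\).

\begin{proposition}\label{prop:freeze}
Let \(b\) be matched with \(\beta_0\), and let \(\max K_0<q_0<1\). There exists \(c>0\) with the following property. Let \(p\to\infty\) along any sequence, and let
\[
\xi_p(r)=\xi(r)+b_pr^p,\qquad b_p\to b,\qquad\liminf\beta_p>\beta_0,\qquad h_p/\beta_p\to0 .
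\]
Then the Parisi measure \(\mu\) of \((\xi_p,\beta_p,h_p)\) satisfies:
\begin{enumerate}
\item the data converge on \([0,q_0]\) to those of \((\xi,\beta_0,0)\), and \(\gamma(q_0)\to\beta_0\);
\item for large \(p\), the set \(K\cap[q_0,1]\) is contained in \([1-e^{-cp},1)\) and has positive mass;
\item for large \(p\), if \(\beta_p\le p\), then \(R<0\) on \([q_p,1]\). In this case, \(K\cap[q_0,1]\) is a single point, which is interior to a \(\sP\)-window.
\end{enumerate}
\end{proposition}

\begin{proof}
Let \(\mu\) minimize the functional \(\cP\) of \((\xi_p,\beta_p,h_p)\) among the measures supported in \(E=[0,q_0]\cup[q_p,1]\). We prove the three claims for this measure, and show along the way that it is the Parisi measure. Let \(g\) be the value of \(\gamma\) on \([q_0,q_p)\).

\smallskip
\emph{The limit of \(\gamma\).}
For fixed \(q\in[q_0,1)\), we have \(\xi_p'(q_p)-\xi_p'(q)\sim bp\). By \eqref{eq:omega}, for any measure supported in \(E\),
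\begin{equation}\label{eq:flat}
v(q,\cdot)-L_g\to0\quad\text{uniformly, together with each derivative,}
\end{equation}
provided that \(g\) stays in a compact subset of \((0,\infty)\). Also, the measures \((\xi_p''-\xi'')(s)(1-s)\,ds\) converge to \(b\delta_1\).

Consider the competitor for which \(\gamma=\gamma_0\) on \([0,1)\), the remaining mass being placed at \(1\). Since \(v_0(q_0,\cdot)=L_{\beta_0}\), Lemma~\ref{lem:cont} gives
\begin{equation}\label{eq:upper}
\limsup\cP(\mu)\le f(\beta_0)+b\beta_0/2 .
\end{equation}
As \(v\ge0\), we have \(\cP(\mu)\ge(b/2-o(1))g\). So \(g\) is bounded above.

Suppose that \(g\le\varepsilon\), for a fixed \(\varepsilon>0\). Replacing \(g\) by \(\varepsilon\) on \([q_0,q_p)\) can only decrease the solution of \eqref{eq:pde}. With \(t=\xi_p'(q_p)-\xi_p'(q_0)\), \eqref{eq:CH} and \(v(q_p,x)\ge|x|\) then give, for large \(p\),
\[
v(q_0,x)\ge\varepsilon^{-1}\log\bigl(2\cosh(\varepsilon x)-e^{-\varepsilon^2t/2}\bigr)\ge\varepsilon^{-1}\log(3/2).
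\]
Hence \(\cP(\mu)\ge\varepsilon^{-1}\log(3/2)-\varepsilon\xi_p'(q_0)/2\), which contradicts \eqref{eq:upper} if \(\varepsilon\) is small. So \(g\) is also bounded away from zero.

Along a subsequence, \(g\to g_\infty\) and \(\gamma\to\gamma_\infty\) almost everywhere on \([0,q_0]\). Extend \(\gamma_\infty\) by \(g_\infty\) on \([q_0,1]\), and let \(\cP_\infty\ge f(g_\infty)\) be the value at \(\gamma_\infty\) of the functional of \((\xi,g_\infty,0)\). By \eqref{eq:flat}, Lemma~\ref{lem:cont}, and the inequality \(\gamma\ge g\) on \([q_0,1]\),
\[
\liminf\cP(\mu)\ge\cP_\infty+bg_\infty/2\ge f(g_\infty)+bg_\infty/2 .
\]
Comparing with \eqref{eq:upper} gives \(g_\infty=\beta_0\), and then \(\gamma_\infty=\gamma_0\) by uniqueness of the Parisi measure. The data therefore converge on \([0,q]\) for each fixed \(q\in[q_0,1)\).

\smallskip
\emph{The intermediate overlaps.}
Let \(3\delta=\min_{[q_0,1]}G_0-\min G_0>0\). Choose \(q\in(q_0,1)\) close to \(1\) and \(\Lambda\) large, so that
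\[
\limsup\frac12\int_q^{1-\Lambda/p}\xi_p''(s)(1-s)\,ds\le\frac{\xi''(1)(1-q)^2}4+\frac b2(1+\Lambda)e^{-\Lambda}<\delta .
\]
We have \(G\to G_0\) uniformly on \([0,q]\), and \(G'(s)\ge-\xi_p''(s)(1-s)/2\) everywhere. So, for large \(p\),
\begin{equation}\label{eq:middle}
G\ge\min_EG+\delta\qquad\text{on }[q_0,s_p],\qquad\text{where }s_p=1-\Lambda/p .
\end{equation}

\smallskip
\emph{The overlaps near \(1\).}
By convexity and \eqref{eq:sandwich}, for \(x\ge1/g\),
\[
v_x(s_p,x)\ge g\bigl(x-L_g(x-1/g)\bigr)\ge1-e^{2-2gx}.
\]
Thus \(1-v_x(s_p,x)^2\le2e^{2-2g|x|}\) for all \(x\). We also have \(e^{gv(s_p,x)}\le2e^{g|x|}\) and \(v(q_0,\cdot)\ge0\). Apply \eqref{eq:transition} between \(q_0\) and \(s_p\), where now \(t\sim be^{-\Lambda}p\). For large \(p\) and \(c=\beta_0^2be^{-\Lambda}/4\), we get
\begin{equation}\label{eq:Gamma}
1-\Gamma(s)\le1-\Gamma(s_p)\le4e^{2-g^2t/2}\le e^{-cp}\qquad\text{for all }s\in[s_p,1].
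\end{equation}
Hence \(G\) is strictly decreasing on \([s_p,1-e^{-cp}]\), whose right endpoint lies in \(E\). Together with \eqref{eq:middle}, this shows that \(G>\min_EG\) on \([q_0,1-e^{-cp})\). In particular, \(\min_EG=\min G\).

Since \(\mu\) is optimal among the measures on \(E\), the formula for the derivative of \(\cP\) shows that \(G=\min_EG\) on \(\supp\mu\). So \(\mu\) is the Parisi measure. The mass of \([1-e^{-cp},1]\) is \(1-g/\beta_p>0\), and the first two claims follow. For the third, \eqref{eq:curv} and \eqref{eq:Gamma} give
\[
\xi_p''A\le\xi_p''(1)\beta_p^2(1-\Gamma)\le Cp^4e^{-cp}<1\qquad\text{on }[q_p,1].\qedhere
\]
\end{proof}

\step{4}{The new atom at low temperature.}

We keep \(\xi\), \(\beta_0\), \(b\), \(q_0\) as in Proposition~\ref{prop:freeze}, fix \(h\in\R\), and set \(\xi_p=\xi+br^p\). The proposition applies to every sequence \(\beta_p\ge p\), so its conclusions are uniform over \(\beta\ge p\). Let \(\mathcal A_p\) be the set of \(\beta\ge p\) for which the Parisi measure of \((\xi_p,\beta,h)\) has exactly one support point in \([q_0,1]\). We denote this point by \(q\).

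\begin{lemma}\label{lem:top}
For large \(p\), the set \(\mathcal A_p\) is bounded, and for every \(\beta\in\mathcal A_p\):
\begin{enumerate}
\item \(K\cap[q_0,1]=\{q\}\);
\item if \(R(q)=0\), then \(\Theta(q,m\beta)>0\) for all \(m\in[0,1]\).
\end{enumerate}
\end{lemma}

\begin{proof}
All estimates below are uniform in \(\beta\in\mathcal A_p\) as \(p\to\infty\), and the constants \(c,C>0\) do not depend on \(p\) or \(\beta\). We have \(\gamma=g=\beta_0+o(1)\) on \([q_0,q)\), while \(\gamma=\beta\) and \(v=L_\beta\) on \([q,1]\). Moreover \(K\cap[q_0,1]\subset[q_p,1)\), and on this last interval \(\xi_p^{(j)}=(b+o(1))p^j\) for \(1\le j\le4\).

\smallskip
\emph{The law of \(X\) is flat on the scale \(1/\beta\).}
Let \(s\in[q_p,q]\) and \(\widetilde X_r=h/\beta+\int_0^r\sqrt{\xi_p''}\,dW\). By Girsanov's theorem and integration by parts, the law of \(X\) on \([0,s]\) has density
\[
\exp\Bigl(\int_{[0,s)}\bigl(v(s,\widetilde X_s)-v(r,\widetilde X_r)\bigr)\,d\gamma(r)-\frac12\int_0^s\xi_p''\gamma^2\,dr\Bigr)
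\]
with respect to that of \(\widetilde X\), where \(d\gamma=\beta\,d\mu\). Conditionally on \(\widetilde X_s=x\), the variable \(\widetilde X_r\) is \(x\xi_p'(r)/\xi_p'(s)\) plus a process whose law does not depend on \(x\). The exponent is then \(2g\)-Lipschitz in \(x\). Consequently, \(X_s\) has a density \(\rho_s\) satisfying
\begin{equation}\label{eq:density}
\Bigl|\log\frac{\rho_s(x)}{\rho_s(0)}+\frac{x^2}{2\xi_p'(s)}\Bigr|\le C|x| .
\end{equation}
Write \(\rho=\rho_q(0)\). By dominated convergence, uniformly over functions with \(|\psi(y)|\le Ce^{-|y|}\),
\begin{equation}\label{eq:lebesgue}
\E\,\psi(\beta X_q)=\frac\rho\beta\Bigl(\int_\R\psi+o(1)\Bigr).
\end{equation}
Let \(S=\sech^2\). We shall use
\begin{equation}\label{eq:integrals}
\int S=2,\qquad\int S^2=\frac43,\qquad\int S^3=\frac{16}{15},\qquad\int S^4=\frac{32}{35}.
\end{equation}
We have \(1-q=\E S(\beta X_q)=(2+o(1))\rho/\beta\) and \(A(q)=(4/3+o(1))\rho\beta\). Since \(R(q)\le0\),
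\begin{equation}\label{eq:AT}
\rho\beta\,\xi_p''(1)\le1,\qquad\beta^2\xi_p''(1)(1-q)\le2 .
\end{equation}
As \(\rho_q\) has integral one, \eqref{eq:density} bounds \(\rho\) below by a positive number depending on \(p\) but not on \(\beta\). So \eqref{eq:AT} shows that \(\mathcal A_p\) is bounded.

\smallskip
\emph{There is no point of \(K\) to the right of \(q\).}
For \(s\in[q,1]\), put \(\tau=\beta^2(\xi_p'(s)-\xi_p'(q))\), which lies in \([0,2]\) by \eqref{eq:AT}. In the time \(\tau\), the process \(\beta X\) is a Brownian motion with drift \(\tanh\). Its semigroup is
\[
Q_\tau\psi(y)=e^{-\tau/2}\sech(y)\,\E\bigl[(\psi\cosh)(y+\sqrt\tau Z)\bigr],
\]
and its generator maps \(S^2\) to \(4S^2-6S^3\). Set
\[
a(\tau)=\int Q_\tau S^2=e^{-\tau/2}\,\E\bigl[(\sech*\sech^3)(\sqrt\tau Z)\bigr].
\]
Applying \eqref{eq:lebesgue} to \(Q_\tau S^2\) and to \(Q_\tau(4S^2-6S^3)\) gives
\[
A(s)=\rho\beta\bigl(a(\tau)+o(1)\bigr),\qquad A'(s)=\rho\beta^3\xi_p''(s)\bigl(a'(\tau)+o(1)\bigr).
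\]
The convolution \(\sech*\sech^3\) is even and decreasing on \([0,\infty)\), since both factors are. Hence \(a'\le-a/2\), and \(a\) is bounded away from zero on \([0,2]\). So \((\log A)'\le-\beta^2\xi_p''/3\), whereas \((\log\xi_p'')'\le Cp\). It follows that \(\Gamma'=\xi_p''A\) is strictly decreasing on \([q,1]\). As \(\Gamma'(q)\le1\), we get \(\Gamma(s)<s\) for \(s>q\).

\smallskip
\emph{There is no point of \(K\) in \([q_p,q)\).}
For \(r\in[q_p,q)\), set \(t_r=\xi_p'(q)-\xi_p'(r)=o(1)\) and \(\lambda_r=\min(\beta,t_r^{-1/2})\), which tends to infinity. By \eqref{eq:CH},
\[
1-v_x(r,x)=\frac{\E\bigl[\bigl(1-\tanh\beta(x+\sqrt{t_r}Z)\bigr)e^{gL_\beta(x+\sqrt{t_r}Z)}\bigr]}{\E\,e^{gL_\beta(x+\sqrt{t_r}Z)}} .
\]
The function \(L_\beta\) is \(1\)-Lipschitz, and \(1-\tanh\beta y\le2e^{-2\lambda_ry}\) for all \(y\in\R\). Therefore \(1-v_x(r,x)^2\le Ce^{-2\lambda_r|x|}\), and \eqref{eq:density} gives
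\begin{equation}\label{eq:deficit}
1-\Gamma(r)\le C\rho_r(0)/\lambda_r .
\end{equation}
By \eqref{eq:transition}, \eqref{eq:sandwich} and \eqref{eq:density}, we also have
\[
\rho\ge\int_{-1}^1\rho_r(y)\varphi_{t_r}(y)e^{-gL_g(y)-g^2t_r/2}\,dy\ge c\rho_r(0).
\]

Suppose that \(s\in K\cap[q_p,q)\). Then \(\Gamma(s)=s\), so \eqref{eq:deficit} and \eqref{eq:AT} give
\[
t_s\le\xi_p''(1)(1-s)\le\frac{C}{\beta\lambda_s}.
\]
For either value of \(\lambda_s\), this implies \(\beta^2t_s\le C\).

Now let \(r\in[s,q)\), so that \(\tau=\beta^2t_r\le C\). Up to an additive constant, \(\beta v(r,y/\beta)\) equals
\[
U(y)=m^{-1}\log\E\cosh^m(y+\sqrt\tau Z),\qquad m=g/\beta=o(1).
\]
Hence \(U'''(y)=\E S'(y+\sqrt\tau Z)+o(1)\), uniformly for \(|y|\le1\). The main term is continuous in \((\tau,y)\) and negative for \(y>0\). It follows that \(\int_{-1}^1(U''')^2\ge c\), and by \eqref{eq:density}, that \(B(r)\ge c\beta^3\rho_r(0)\). On the other hand, \eqref{eq:curv} and \eqref{eq:deficit} give
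\[
D(r)\le\beta^3(1-\Gamma(r))\le C\beta^2\rho_r(0).
\]
Thus \(A'=\xi_p''(B-2gD)>0\) on \((s,q)\), and so \(\Gamma'<\Gamma'(q)\le1\) there. This contradicts \(\Gamma(s)-s=\Gamma(q)-q\), and proves the first claim.

\smallskip
\emph{The sign of \(\Theta\).}
At time \(q\), with \(S\) evaluated at \(\beta x\), we have
\[
v_{xx}=\beta S,\qquad v_{xxx}^2=4\beta^4(S^2-S^3),\qquad v_{xxxx}=\beta^3(4S-6S^2).
\]
By \eqref{eq:lebesgue} and \eqref{eq:integrals},
\[
B\sim\tfrac{16}{15}\rho\beta^3,\quad D\sim\tfrac{16}{15}\rho\beta^2,\quad\E v_{xxxx}^2\sim\tfrac{320}{105}\rho\beta^5,\quad\E v_{xx}v_{xxx}^2\sim\tfrac{64}{105}\rho\beta^4,\quad\E v_{xx}^4\sim\tfrac{96}{105}\rho\beta^3 .
\]
If \(R(q)=0\), then \(\rho\beta\ge cp^{-2}\). Hence \(\kappa=O(p^{-3})=o(\rho\beta^3)\) and \(\kappa'=O(p^{-2})=o(\xi_p''\rho\beta^5)\). Substituting in the definition of \(\Theta\), we find, uniformly in \(m\in[0,1]\),
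\[
\Theta(q,m\beta)=\frac{16}{15}\,\xi_p''(q)\rho^2\beta^7\Bigl(\frac{128-96m}{105}+o(1)\Bigr)>0 .\qedhere
\]
\end{proof}

\step{5}{The induction.}

Suppose that \((\xi,\beta_0,0)\) is stable of type \(w\), with cover \(J_1,\dots,J_n\subset[0,q_0)\) for some \(q_0<1\). Let \(b\) be matched with \(\beta_0\), and fix \(h\in\R\). We show that, for every large \(p\), the triple \((\xi_p,\beta,h)\) is stable of type \(w\sP\) for one value of \(\beta\), and stable of type \(w\sI\) for another.

By Proposition~\ref{prop:freeze} and Lemma~\ref{lem:cont}, we can fix \(p\) so large that the following holds for \emph{all} \(\beta\ge p\). The \(J_i\) are windows of the same kind as before, they contain the required number of support points, and their interiors contain \(K\cap[0,q_0]\). In addition, \((q_0,1)\) meets the support. We also take \(p\) large enough for Lemma~\ref{lem:top} to apply.

At \(\beta=p\), the third claim of Proposition~\ref{prop:freeze} shows that \((\xi_p,\beta,h)\) is stable of type \(w\sP\).

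Next, consider the set \(\mathcal B=[p,\infty)\setminus\mathcal A_p\) of inverse temperatures for which \((q_0,1)\) contains at least two support points. It is nonempty by Lemma~\ref{lem:top}, and it does not contain \(p\). It is open, by continuity of the Parisi measure. So \(\beta_*=\inf\mathcal B\) belongs to \(\mathcal A_p\) and is a limit of points of \(\mathcal B\).

At \(\beta_*\), Lemma~\ref{lem:top} gives \(K\cap[q_0,1]=\{q\}\). Let \(J\) be a small compact interval around \(q\). If \(R(q)<0\), then \(J\) is a \(\sP\)-window, and \(J_1,\dots,J_n,J\) is a cover. By Lemmas~\ref{lem:cont} and~\ref{lem:window}, all \(\beta\ge p\) close to \(\beta_*\) would then lie in \(\mathcal A_p\), which is impossible. Therefore \(R(q)=0\), and \(J\) is an \(\sI\)-window by Lemma~\ref{lem:top}. For \(\beta\in\mathcal B\) close to \(\beta_*\), the cover \(J_1,\dots,J_n,J\) persists, and \(J\) contains two support points. So \((\xi_p,\beta,h)\) is stable of type \(w\sI\).

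To obtain a given word of length \(n\ge2\), we start from the SK model, for which Step~2 supplies the first letter, and apply this construction \(n-1\) times with increasing even degrees. We use zero field in every application but the last, where we use the prescribed field \(h\). Since stability is an open condition, Theorem~\ref{thm:types} follows.\qed

\section{Proof of Theorem~\ref{thm:melt}}

In this section, \(h=0\), the unperturbed model is \(r^2/2\), and \(\theta\) stands for either \(\beta\) or \(\beta'\).

\step{1}{Choice of the coefficient.}

Choose \(\delta\in(0,1)\) such that \(1+\delta<\beta\) and \eqref{eq:SK} holds at all inverse temperatures in \([1-\delta,1+\delta]\). Fix \(q_0\in(\eta,1)\). Let \(b_-\) and \(b_+\) be matched with \(1+\delta\) and \(1-\delta\) respectively, and let \(\mathcal J\) be the closed segment between them. For \(b\in\mathcal J\), the function \eqref{eq:limit} is a convex combination of those for \(b_-\) and \(b_+\). By Lemma~\ref{lem:match}, \(b\) is thus matched with some \(\beta_0\in[1-\delta,1+\delta]\).

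Apply Proposition~\ref{prop:freeze} and Lemma~\ref{lem:cont} along convergent sequences in \(\mathcal J\). For large \(p\), all \(b\in\mathcal J\), and both values of \(\theta\), the triple \((r^2/2+br^p,\theta,0)\) has a cover consisting of the \(\sI\)-window \([0,\eta]\) and a \(\sP\)-window near \(1\), the latter having positive mass. Since the support contains \(0\), Lemma~\ref{lem:window} shows that the type is \(\sP\sP\) or \(\sI\sP\). In the first case, \(K\cap[0,\eta]=\{0\}\).

Let \(\mathcal S\) be the set of \(b\in\mathcal J\) for which the type at \(\beta'\) is \(\sP\sP\). Its complement is open, so \(\mathcal S\) is closed. The SK model is stable of type \(\sP\) at \(1-\delta\) and of type \(\sI\) at \(1+\delta\). Hence, for large \(p\), we have \(b_+\in\mathcal S\) and \(b_-\notin\mathcal S\). Let \(b_p\in\mathcal S\) be a boundary point of \(\mathcal S\) relative to \(\mathcal J\), and set \(\xi_p=r^2/2+b_pr^p\).

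Write \(\chi(\theta)=v_{xx}(0,0)\) for the Parisi measure of \((\xi_p,\theta,0)\), so that \(R(0)=\chi(\theta)^2-1\). If \(R(0)<0\) at \(\beta'\), then the triple would be stable of type \(\sP\sP\), and \(b_p\) would be interior to \(\mathcal S\). Together with \eqref{eq:contact}, this gives
\begin{equation}\label{eq:chi}
\chi(\beta)\le1=\chi(\beta').
\end{equation}

\step{2}{Comparison of the two temperatures.}

We claim that the type at \(\beta\) is \(\sI\sP\) for all large \(p\). Suppose instead that it is \(\sP\sP\) along a sequence \(p\to\infty\). We may assume that \(b_p\to b\), where \(b\) is matched with \(\beta_0<\beta\). For each of the two values of \(\theta\), the Parisi measure is then
\[
\frac g\theta\,\delta_0+\Bigl(1-\frac g\theta\Bigr)\delta_q,\qquad g\to\beta_0,\qquad1-q\le e^{-cp}.
\]
Set
\[
T=\xi_p'(q)\sim bp,\qquad\varepsilon=\frac{e^{-g^2T/2}}{\sqrt{2\pi T}},\qquad\omega_{g,\theta}(x)=2\cosh(gx)-e^{gL_\theta(x)}.
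\]
The quantity \(\varepsilon\) is exponentially small in \(p\). By \eqref{eq:transition} and \eqref{eq:sandwich}, the density of \(X_q\) is at most \(2\varepsilon e^{g|x|}\). Hence
\[
1-q=\E\sech^2(\theta X_q)=O(\varepsilon).
\]
Differentiating \eqref{eq:CH} twice at the origin, we obtain
\begin{equation}\label{eq:chig}
\chi(\theta)=\theta(1-q)+gq=g+O(\varepsilon).
\end{equation}

By \eqref{eq:omega}, the value of the functional at this measure is
\begin{equation}\label{eq:twoatoms}
\frac1g\log(2-e_g)+\frac g2\,\xi_p(1)+\frac{\theta-g}2\int_q^1\xi_p''(s)(1-s)\,ds,
\end{equation}
where \(e_g=e^{-g^2T/2}\,\E\,\omega_{g,\theta}(\sqrt TZ)\). Since \(e^{gL_\theta(x)}=e^{g|x|}(1+e^{-2\theta|x|})^{g/\theta}\), both \(\omega_{g,\theta}\) and \(\partial_g\omega_{g,\theta}\) are bounded by \(Ce^{-c|x|}\) for \(g\) near \(\beta_0\). With \(\Omega(\theta)=\int_\R\omega_{\beta_0,\theta}\), dominated convergence gives
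\[
e_g=\varepsilon\bigl(\Omega(\theta)+o(1)\bigr),\qquad\partial_ge_g=-gT\varepsilon\bigl(\Omega(\theta)+o(1)\bigr).
\]
The function \(\Omega\) is strictly increasing, because \(L_\theta\) is strictly decreasing in \(\theta\).

As \(0<g<\theta\), the derivative of \eqref{eq:twoatoms} in \(g\) vanishes. The integral in \eqref{eq:twoatoms} is \(O(p^2\varepsilon^2)\), so
\begin{equation}\label{eq:stationary}
\frac{\log2}{g^2}=\frac{\xi_p(1)}2+T\varepsilon\Bigl(\frac{\Omega(\theta)}2+o(1)\Bigr).
\end{equation}
Introduce the following quantities, which do not depend on \(\theta\):
\[
\bar g=\sqrt{\frac{2\log2}{\xi_p(1)}},\qquad\bar T=\xi_p'(1),\qquad\bar\varepsilon=\frac{e^{-\bar g^2\bar T/2}}{\sqrt{2\pi\bar T}}.
\]
Both \(g-\bar g=O(T\varepsilon)\) and \(T-\bar T=O(p^2\varepsilon)\) are exponentially small. Hence \(\varepsilon/\bar\varepsilon\to1\). Combining \eqref{eq:stationary} with \eqref{eq:chig}, and using \(\bar T\to\infty\), we arrive at
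\begin{equation}\label{eq:heating}
\chi(\theta)=g+O(\bar\varepsilon)=\bar g-\bar T\bar\varepsilon\Bigl(\frac{\beta_0^3\,\Omega(\theta)}{4\log2}+o(1)\Bigr).
\end{equation}
Since \(\Omega(\beta)<\Omega(\beta')\), this gives \(\chi(\beta)>\chi(\beta')\) for large \(p\), in contradiction with \eqref{eq:chi}. The claim is proved.

It remains to identify the mass at the origin. At \(\beta'\), the origin is an isolated point of the support, hence an atom. At \(\beta\), it is the left endpoint of an interval of the support, so Lemma~\ref{lem:window} gives \(\beta\mu_\beta(\{0\})=\gamma(0)=M(0)\). Now \(v_{xxx}(0,0)=0\) by symmetry, and \(\xi_p'''(0)=0\) for \(p\ge4\). So \(M(0)=0\), which completes the proof.\qed

\end{document}
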